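# Five of the Six Hypotheses Are Equivalent: Partial Information about SAT Implies P = NP

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose a polynomial-time algorithm, given any batch of circuits, prints a list of bit vectors, one of which tells exactly which circuits are satisfiable. We prove that then P = NP. Consequently each of the following implies P = NP:

- SAT is truth-table reducible to a P-selective set, or to an approximable set;
- $\mathrm{FP}^{\mathrm{NP}}_{\parallel}=\mathrm{FP}^{\mathrm{NP}[\log]}$;
- SAT is $O(\log n)$-membership comparable;
- NP has a sparse hard set under disjunctive or majority reductions.

Thus the first five of the "six hypotheses" of Buhrman, Fortnow and Torenvliet (1997) are equivalent, and Mahaney's theorem extends to disjunctive reductions. More generally, $k(n)$-membership comparability puts SAT in deterministic time $2^{O(k(n^c))}n^{O(1)}$. The proofs relativize, and no relativizing proof derives P = NP from an arity beyond $O(\log n)$.

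## 1. Introduction

### 1.1 The problem

Buhrman, Fortnow and Torenvliet [BFT97] collected six hypotheses. Definitions are in Section 2.

- **H1.** P = NP.
- **H2.** SAT is truth-table reducible to a P-selective set.
- **H3.** SAT is truth-table reducible to a $k$-membership comparable ("$k$-approximable") set, for some constant $k$.
- **H4.** $\mathrm{FP}^{\mathrm{NP}}_{\parallel}=\mathrm{FP}^{\mathrm{NP}[\log]}$.
- **H5.** SAT is $O(\log n)$-membership comparable.
- **H6.** SAT can be solved in polynomial time on instances with at most one satisfying assignment.

Each implies the next, the last implication being due to Sivakumar [Siv99]. The problem is whether any of H2–H6 implies P = NP. We also consider two further statements.

- **H7.** SAT reduces to a sparse set by a threshold reduction. Disjunctive and majority reductions are special cases.
- **H8.** SAT has a polynomial-time *enumerator*: an algorithm that, given circuits $C_1,\dots,C_m$, prints a list of vectors containing their satisfiability vector.

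### 1.2 Best previous results

**Selective and comparable sets.** Selman [Sel79] proved that P = NP if SAT is P-selective. Beigel [Bei88] and Toda [Tod91] derived NP = RP from H3 and H2. Agrawal and Arvind [AA96], Beigel, Kummer and Stephan [BKS95], and Ogihara [Ogi95] obtained P = NP in restricted cases. These include reductions to P-selective sets with $n^{\alpha}$ nonadaptive queries, and comparability of arity $\alpha\log n$, in both cases for $\alpha<1$. For arbitrary $\alpha$, Sivakumar's theorem gives NP = RP through [VV86].

Recently, Ben Daniel [BD26b] showed that arity $O(\log^d n)$ puts SAT in *randomized* time $2^{O(\log^d n)}$, and that it gives NEXP = REXP and UEXP = EXP.

**Bounded queries.** Krentel [Kre88] proved that $\mathrm{FP}^{\mathrm{NP}}=\mathrm{FP}^{\mathrm{NP}[\log]}$ implies P = NP. The weaker hypothesis H4 was known to give NP = RP and subexponential deterministic algorithms for SAT [JT95, NS96, BFT97].

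That $f(n)+1$ queries to SAT compute more functions than $f(n)$ queries was known from P ≠ NP for $f(n)\le(1-\varepsilon)\log n$, by work of Krentel and Beigel. For general $f(n)=O(\log n)$ it was known from $\Sigma_3^p\ne\Pi_3^p$ [ABG03].

**Sparse sets.** A sparse NP-hard set implies P = NP for many-one [Mah82], bounded truth-table [OW91] and conjunctive reductions [AHH+93]. For disjunctive reductions the known consequences were H6, hence NP = RP, by the methods of [CNS96], and $\mathrm{PH}=\mathrm{P}^{\mathrm{NP}}$ [AKM96]. See the survey [GH00].

### 1.3 New results

**Theorem 1.** There is an absolute constant $c$ such that, if SAT has an enumerator running in time $T$, then SAT is decidable in deterministic time $n^{O(1)}\,T(n^c)$.

**Theorem 2.** Each of H2, H3, H4, H5, H7 and H8 is equivalent to P = NP.

**Theorem 3.**

(a) If SAT is $k(n)$-membership comparable, then $\mathrm{SAT}\in\mathrm{DTIME}\big(2^{O(k(n^c))}n^{O(1)}\big)$ for a constant $c$. In particular, arity $O(\log^d n)$ with $d\ge1$ implies $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{O(\log^d n)})$ and EXP = NEXP.

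(b) If SAT reduces by a threshold reduction to a set with at most $\rho(n)$ strings of length at most $n$, then $\mathrm{SAT}\in\mathrm{DTIME}\big((n\,\rho(n^c))^{O(1)}\big)$ for a constant $c$.

**Corollary 4.** Assume P ≠ NP.

(a) Every set that is NP-hard under truth-table reductions is p-superterse.

(b) Let $f(n)=O(\log n)$ be computable in time $\mathrm{poly}(n)$. Some function computable in polynomial time with $f(n)+1$ parallel queries to SAT is not computable in polynomial time with $f(n)$ adaptive queries to any oracle.

We do not settle whether H6 implies P = NP. That implication fails relative to an oracle [BBF98], whereas our proofs relativize. Section 6 discusses this and the other limits of the method.

### 1.4 Method and credit

Our method shares three ideas with Ben Daniel's approach to turning partial membership information into exact recognition [BD26a]:

1. A second-moment bound shows that a small-bias sample rarely misses a large set of certificates.
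2. Partial information leaves only polynomially many labelings of a polynomial-size sample. In [BD26a] these are the cuts of a Hamiltonian path.
3. Hashed restrictions of a circuit can be passed to a solver for unique solutions.

In [BD26a] the good random choices are shown to exist and are stored as advice. Our observation is that a sample only has to be good for the polynomially many labelings that remain possible. These can be listed, so a good sample can be *computed*.

We cut the space of assignments by one linear equation at a time, and maintain a polynomial-size population of subspaces, most of which contain a solution. If a member contains only a few solutions, we find one directly. Otherwise, small-bias hyperplanes split the population into a larger one that is almost as good. The enumerator lists the candidates for which new members contain solutions. We then shrink the population to its original size in a way that is nearly lossless for every candidate, and hence for the true one.

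The remaining ingredients are classical. Linear cuts come from [VV86] and the small-bias set from [AGHP92]. Shrinking is the method of pessimistic estimators [Rag88], and the population is reminiscent of "go with the winners" [AV94]. To build enumerators from H5 and H7, we combine the census technique [Mah82, Hem89] with the polynomial encodings of [Siv99] and [CNS96].

## 2. Preliminaries

### 2.1 Definitions

Logarithms are base two, except $\ln$. SAT denotes satisfiability of Boolean circuits. A circuit of encoding length $n$ has at most $n$ inputs, and malformed encodings count as unsatisfiable circuits. All our hypotheses about reductions, comparators and enumerators transfer between NP-complete sets through many-one reductions, with a polynomial change in lengths.

A *batch* is a nonempty tuple $(C_1,\dots,C_m)$ of circuits, with repetitions allowed. Its *satisfiability vector* $\chi\in\{0,1\}^m$ has $\chi_j=1$ exactly when $C_j$ is satisfiable. An *enumerator* is a deterministic algorithm that maps each batch to a list of vectors in $\{0,1\}^m$ containing $\chi$. It *runs in time $T$*, for a nondecreasing function $T$, if it takes at most $T(s)$ steps on batches of total length $s$. No consistency between different lists is assumed.

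The bounds $k(n)$ and $\rho(n)$ are always positive, nondecreasing integer functions computable in time $\mathrm{poly}(n)$.

A set $A$ is *$k(n)$-membership comparable* if a polynomial-time *comparator*, given $1^n$ and $k(n)$ strings of length at most $n$, outputs a vector in $\{0,1\}^{k(n)}$ other than their membership vector. The usual definition [Ogi95, Siv99] implies this one.

A set $A$ is *P-selective* if a polynomial-time function, given two strings, returns one of them, and returns a member of $A$ whenever there is one. Such a set is 2-membership comparable: exclude the case in which only the unselected string is a member.

A set $A$ is *p-superterse* if there is no constant $k$ and no oracle $X$ such that the membership vector of $k$ strings in $A$ can be computed in polynomial time with $k-1$ queries to $X$.

The class $\mathrm{FP}^{\mathrm{NP}}_{\parallel}$ consists of the functions computable in polynomial time with nonadaptive queries to SAT. The class $\mathrm{FP}^{\mathrm{NP}[\log]}$ allows $O(\log n)$ adaptive queries instead. A *truth-table reduction* is a polynomial-time reduction with nonadaptive queries.

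A set is *sparse* if it has polynomially many strings of length at most $n$. A *threshold reduction* from $A$ to $B$ maps $x$, in polynomial time, to strings $y_1,\dots,y_l$ and signed integers $w_1,\dots,w_l,\theta$ written in unary, such that
$$x\in A\iff \sum_j w_j\,[y_j\in B]\ge\theta .$$
Unit weights give the disjunctive, conjunctive and majority reductions. No gap around the threshold is assumed.

### 2.2 Two cited results

These are used only in Section 4.

**Sauer–Shelah lemma** [Sau72, She72]. Let $\Lambda\subseteq\{0,1\}^b$. Suppose that on every set of $k$ coordinates, some pattern is taken by no member of $\Lambda$. Then $|\Lambda|\le\sum_{i<k}\binom bi$.

**Sudan's algorithm** ([Sud97], as used in [Siv99]). Given $L$ distinct pairs in $\mathbb F_q\times\mathbb F_q$ and an integer $m\ge1$, one can list all polynomials of degree at most $m$ whose graphs contain more than $\sqrt{2mL}$ of the pairs, in deterministic time $\mathrm{poly}(q,m,L)$. Pairs may share a first coordinate.

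### 2.3 A small-bias family

Let $q=2^b$. The field $\mathbb F_q$ can be constructed by exhaustive search in time $\mathrm{poly}(q)$. Identify it with $\mathbb F_2^b$ through a basis, and write $\langle\cdot,\cdot\rangle$ for the dot product on $\mathbb F_2^b$.

For $x\in\mathbb F_2^d$, put $P_x(X)=\sum_{j=1}^d x_jX^{j-1}$. For $u,z\in\mathbb F_q$, define $a(u,z)\in\mathbb F_2^d$ by $a(u,z)_j=\langle z,u^{j-1}\rangle$. By linearity,
$$a(u,z)\cdot x=\langle z,P_x(u)\rangle. \tag{1}$$
For $x\ne0$, averaging first over $z$ gives
$$\mathbb E_{u,z}\,(-1)^{a(u,z)\cdot x}=\Pr_u[P_x(u)=0]\le d/q. \tag{2}$$
This is the powering construction of [AGHP92].

## 3. From an enumerator to a SAT algorithm

This section proves Theorem 1. Let $E$ be an enumerator running in time $T$. Let $C$ be a circuit of length $n\ge2$ with $N\ge1$ inputs; the other cases are trivial. Let $S\subseteq\mathbb F_2^N$ be its set of satisfying assignments. Put
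$$\delta=\frac1{4N},\qquad t=8N,\qquad K=32N^3,$$
and let $q$ be the least power of two with $q\ge8N^2$. We use Section 2.3 with $d=N$.

A linear subspace $V\subseteq\mathbb F_2^N$ is represented by at most $N$ linear equations. Call $V$ *live* if $S\cap V\ne\varnothing$, and *dead* otherwise. The circuit
$$C_V(x)=C(x)\wedge[x\in V]$$
has length $\mathrm{poly}(n)$ and is satisfiable exactly when $V$ is live.

### 3.1 Subspaces with few solutions

Define $\mathrm{Probe}(V)$ as follows. For every $(u,v)\in\mathbb F_q^2$, apply $E$ to the batch of $N$ circuits
$$C_V(x)\wedge[P_x(u)=v]\wedge x_j\qquad(j=1,\dots,N).$$
Every listed vector lies in $\{0,1\}^N$. Evaluate $C$ on each of them, and report any satisfying assignment found.

**Lemma 5.** If $1\le|S\cap V|\le t$, then $\mathrm{Probe}(V)$ finds a satisfying assignment.

*Proof.* Fix $w\in S\cap V$. For each other $w'\in S\cap V$, the polynomials $P_w$ and $P_{w'}$ agree on at most $N-1$ points. Since $(t-1)(N-1)<q$, there is a point $u$ at which $P_w$ differs from every such $P_{w'}$.

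Put $v=P_w(u)$. Then $w$ is the only satisfying assignment of $C_V(x)\wedge[P_x(u)=v]$. The satisfiability vector of the batch for $(u,v)$ is therefore $w$ itself, so $E$ lists $w$. ∎

### 3.2 Subspaces with many solutions

A subspace $V$ with $\dim V\ge1$ has $q^2$ *children*, indexed by $(u,z)\in\mathbb F_q^2$ and counted with multiplicity. If the functional $x\mapsto a(u,z)\cdot x$ is not identically zero on $V$, the child is
$$V_{u,z}=\{x\in V: a(u,z)\cdot x=0\}.$$
Otherwise $V_{u,z}=\{x\in V:x_j=0\}$, where $j$ is the first coordinate not identically zero on $V$. Every child has dimension $\dim V-1$ and one more equation than $V$.

**Lemma 6.** If $|S\cap V|>t$, then at most $\delta q^2$ children of $V$ are dead.

*Proof.* Put $R=S\cap V$ and $F(u,z)=\mathbb E_{x\in R}(-1)^{a(u,z)\cdot x}$.

Suppose $x\mapsto a(u,z)\cdot x$ is not constant on $R$. Then it is not identically zero on $V$, and it vanishes at some point of $R$. Hence $V_{u,z}$ is live. It follows that every dead child has $F(u,z)^2=1$.

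By (2), the fraction of dead children is therefore at most
$$\mathbb E_{u,z}F(u,z)^2=\mathbb E_{x,x'\in R}\,\mathbb E_{u,z}(-1)^{a(u,z)\cdot(x+x')}\le\frac1{|R|}+\frac Nq\le\frac1{8N}+\frac1{8N}=\delta.\qquad∎$$

### 3.3 One sample for all candidate labelings

**Lemma 7.** Let $\mathcal L$ be a nonempty list of at most $2^N$ vectors in $\{0,1\}^m$, each with at most $\mu m$ zeros. In time $|\mathcal L|\cdot\mathrm{poly}(m,N)$ one can compute indices $i_1,\dots,i_K\in\{1,\dots,m\}$, with repetitions allowed, such that for every $v\in\mathcal L$ at most $(\mu+\delta)K$ of the bits $v_{i_1},\dots,v_{i_K}$ are zero.

*Proof.* Once $i_1,\dots,i_j$ are chosen, let $Z_j(v)$ be the number of zeros among $v_{i_1},\dots,v_{i_j}$, and put
$$\Phi_j=\sum_{v\in\mathcal L}(1+\delta)^{Z_j(v)}.$$
Choose $i_{j+1}$ to minimize $\Phi_{j+1}$, by trying all $m$ values. The number $(4N)^j\Phi_j$ is an integer with $\mathrm{poly}(N)$ bits, so this can be done exactly within the time bound.

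A uniformly random $i_{j+1}$ would multiply each summand by at most $1+\delta\mu$ in expectation. Hence the minimizer satisfies $\Phi_{j+1}\le(1+\delta\mu)\Phi_j$. Since $\Phi_0\le2^N$, we obtain $\Phi_K\le e^{N+K\delta\mu}$.

Fix $v\in\mathcal L$ and put $Z=Z_K(v)$. Then $Z\ln(1+\delta)\le N+K\delta\mu$. Using $\ln(1+\delta)\ge\delta-\delta^2/2$, $Z\le K$ and $N=K\delta^2/2$, we get
$$Z\delta\le N+K\delta\mu+K\delta^2/2=K\delta(\mu+\delta).\qquad∎$$

### 3.4 The algorithm

The population $\mathcal P_i$ is a sequence of $K$ subspaces of dimension $N-i$. Let $\mathcal P_0$ consist of $K$ copies of $\mathbb F_2^N$. For $i=0,\dots,N-1$, do the following.

1. Run $\mathrm{Probe}(V)$ for every $V$ in $\mathcal P_i$. If a satisfying assignment is found, accept.
2. Let $V_1,\dots,V_m$ be all children of all members of $\mathcal P_i$, so $m=Kq^2$. Compute $\mathcal L=E(C_{V_1},\dots,C_{V_m})$. If $|\mathcal L|>2^N$, decide $C$ by exhaustive search and stop.
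3. Put $\mu_i=(2i+1)\delta$. Delete from $\mathcal L$ every vector with more than $\mu_i m$ zeros. If no vector remains, reject.
4. Apply Lemma 7 to $\mathcal L$ with $\mu=\mu_i$. Let $\mathcal P_{i+1}$ consist of the $K$ selected children.

After the last round, accept if $C(0^N)=1$, and reject otherwise.

**Correctness.** The algorithm accepts only after finding a satisfying assignment, so it rejects when $S=\varnothing$.

Suppose $S\ne\varnothing$. We show by induction that step 3 never rejects and that, whenever $\mathcal P_i$ is constructed,
$$\text{at most } 2i\delta K \text{ members of }\mathcal P_i\text{ are dead.} \tag{3}$$
This holds for $i=0$. Assume it holds for some $i<N$. If the algorithm stops in step 1 or step 2, it accepts, as required.

Otherwise, Lemma 5 shows that every live member of $\mathcal P_i$ contains more than $t$ solutions. By Lemma 6, the live members together have at most $\delta Kq^2$ dead children. By (3), the dead members together have at most $2i\delta Kq^2$ children. So at most $\mu_i m$ of $V_1,\dots,V_m$ are dead.

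The true satisfiability vector is in $\mathcal L$ and therefore survives step 3. Lemma 7 applies to this vector in particular. Hence at most $(\mu_i+\delta)K=2(i+1)\delta K$ members of $\mathcal P_{i+1}$ are dead, which completes the induction.

If all $N$ rounds finish, then at most $2N\delta K=K/2$ members of $\mathcal P_N$ are dead. Every member of $\mathcal P_N$ is the zero subspace. Thus $0^N\in S$, and the algorithm accepts.

**Running time.** There are at most $N(Kq^2+1)$ calls to $E$. Every queried circuit is $C$ conjoined with $O(N)$ affine equations over $\mathbb F_2$. In particular, no query contains the code of $E$. Every batch therefore has length at most $n^c$ for an absolute constant $c$, and every list has at most $T(n^c)$ entries.

Processing a list costs $\mathrm{poly}(n)$ per entry. Exhaustive search occurs only when $2^N<T(n^c)$. The total time is $n^{O(1)}T(n^c)$, which proves Theorem 1. ∎

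## 4. Building enumerators

### 4.1 The standard cases

The next proposition is known (see [BFT97]). We include its proof for completeness.

**Proposition 8.** Each of H2, H3 and H4 implies H8.

*Proof.* H2 implies H3 with $k=2$.

Assume H3, with SAT truth-table reducible to a $k$-membership comparable set $A$. Given a batch, let $y_1,\dots,y_M$ be all the queries that the reduction makes on its circuits. Run the comparator on every $k$-subset of these $M$ positions. Let $\Lambda_j\subseteq\{0,1\}^j$ consist of the vectors that avoid the excluded pattern on every $k$-subset of $\{1,\dots,j\}$.

By the Sauer–Shelah lemma, $|\Lambda_j|\le(M+1)^k$. Every member of $\Lambda_{j+1}$ extends a member of $\Lambda_j$, so these sets can be computed successively in polynomial time. The true answer vector lies in $\Lambda_M$. Evaluating the reduction under each member of $\Lambda_M$ gives the required list.

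Assume H4. The map from a batch to its satisfiability vector lies in $\mathrm{FP}^{\mathrm{NP}}_{\parallel}$. So a polynomially clocked machine computes it with $O(\log s)$ queries on batches of length $s$. Run that machine on all possible answer sequences and list the outputs of the correct length. ∎

### 4.2 Parities of the satisfiability vector

For the rest of this section, fix a batch $(C_1,\dots,C_m)$ of total length $s\ge\max(m,2)$. Let $\chi$ be its satisfiability vector and $r^*$ the number of ones in $\chi$. We use Section 2.3 with $d=m$.

For $0\le r\le m$ and $a\in\mathbb F_2^m$, define a circuit whose inputs are a vector $x\in\{0,1\}^m$ and assignments $\sigma_1,\dots,\sigma_m$:
$$D_{r,a}=[x\text{ has exactly }r\text{ ones}]\ \wedge\ \bigwedge_{j=1}^m\big(\neg x_j\vee C_j(\sigma_j)\big)\ \wedge\ [a\cdot x=1].$$
These circuits can be constructed in polynomial time. They all have length at most $p(s)$, for one fixed polynomial $p$.

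**Lemma 9.** $D_{r^*,a}$ is satisfiable if and only if $a\cdot\chi=1$.

*Proof.* For a given $x$, the middle condition can be satisfied exactly when $x\le\chi$ coordinatewise. The only such $x$ with $r^*$ ones is $\chi$. ∎

Our enumerators do not know $r^*$. They try all $m+1$ values of $r$ and print the union of the resulting lists.

### 4.3 Comparators

**Proposition 10.** If SAT is $k(n)$-membership comparable, then it has an enumerator running in time $2^{O(k(p(s)))}s^{O(1)}$.

*Proof.* We apply Sivakumar's reconstruction method [Siv99] to the circuits $D_{r,a}$. Put
$$k=k(p(s)),\qquad b=10k+2\lceil\log s\rceil,\qquad q=2^b.$$
Then $q>4m^2$. Let $e_1,\dots,e_b$ be the standard basis of $\mathbb F_2^b$, and fix $r$.

For each $u\in\mathbb F_q$, consider the $b$ circuits $D_{r,a(u,e_i)}$ for $i=1,\dots,b$. Run the comparator, with length parameter $p(s)$, on every $k$-subset of them. Let $\Lambda_u\subseteq\mathbb F_2^b=\mathbb F_q$ consist of the vectors that avoid all the excluded patterns. The Sauer–Shelah lemma and the entropy bound on binomial sums give
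$$|\Lambda_u|\le\sum_{i\le b/10}\binom bi\le2^{H(1/10)\,b}\le q^{1/2},$$
where $H$ is the binary entropy function and $H(1/10)<1/2$.

Apply Sudan's algorithm to the at most $q^{3/2}$ pairs $(u,v)$ with $v\in\Lambda_u$. Print every $x\in\{0,1\}^m$ for which $P_x$ is returned.

Suppose $r=r^*$. By Lemma 9 and (1), the satisfiability vector of the $b$ circuits for $u$ is $P_\chi(u)$. Thus $P_\chi(u)\in\Lambda_u$ for all $q$ values of $u$. The inequality $q>4m^2$ gives $q>\sqrt{2mq^{3/2}}$, so $\chi$ is printed.

For every $r$, the work is $2^{O(b)}s^{O(1)}$, which is the stated bound. ∎

### 4.4 Threshold reductions

We use the standard list decoder for a Reed–Solomon code concatenated with the Hadamard code.

**Lemma 11.** Let $1/\gamma$ be a positive integer and let $q>32m/\gamma^4$ be a power of two. Given a rational table $g:\mathbb F_q^2\to[-1,1]$, one can compute, in time polynomial in the length of the table, a list containing every $x\in\mathbb F_2^m$ with
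$$\Big|\mathbb E_{u,z}\,g(u,z)(-1)^{a(u,z)\cdot x}\Big|\ge\gamma. \tag{4}$$

*Proof.* Put
$$\hat g_u(v)=\mathbb E_z\,g(u,z)(-1)^{\langle z,v\rangle},\qquad \Lambda_u=\{v:|\hat g_u(v)|\ge\gamma/2\}.$$
Parseval's identity gives $|\Lambda_u|\le4/\gamma^2$.

If $x$ satisfies (4), then $\mathbb E_u|\hat g_u(P_x(u))|\ge\gamma$ by (1). Since $|\hat g_u|\le1$, we have $P_x(u)\in\Lambda_u$ for at least $\gamma q/2$ values of $u$.

There are at most $4q/\gamma^2$ pairs $(u,v)$ with $v\in\Lambda_u$. The assumption on $q$ gives $\gamma q/2>\sqrt{8mq/\gamma^2}$. Hence Sudan's algorithm, applied to these pairs, returns $P_x$. ∎

**Proposition 12.** Suppose SAT reduces by a threshold reduction to a set $B$ with at most $\rho(n)$ strings of length at most $n$. Then SAT has an enumerator running in time $\big(s\,\rho(s^{O(1)})\big)^{O(1)}$.

*Proof.* Let $W=s^{O(1)}$ bound the output length of the reduction on all circuits of length at most $p(s)$. Then $W$ bounds the number of queries, their lengths, and $|\theta|+\sum_j|w_j|$. Put
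$$\gamma=\frac1{4W(\rho(W)+1)},$$
and let $q$ be the least power of two exceeding $32m/\gamma^4$. There is no circularity here, because the length bound $p(s)$ does not depend on $q$.

Fix $r$ and run the reduction on $D_{r,a(u,z)}$ for all $(u,z)\in\mathbb F_q^2$. Let $\theta(u,z)$ be the threshold, and put $g_\star(u,z)=\tfrac12-\theta(u,z)$. For each string $y$, let $g_y(u,z)$ be the total weight placed on the query $y$, or zero if $y$ is not queried.

All these tables have entries in $[-2W,2W]$, and at most $Wq^2$ strings are queried in total. Apply Lemma 11 to $g_\star/(2W)$ and to $g_y/(2W)$ for every queried $y$. Print the union of the lists. This requires no access to $B$ and takes the stated time.

Suppose $r=r^*$, and consider
$$G=g_\star+\sum_{y\in B,\ |y|\le W}g_y .$$
The weights and thresholds are integers. So Lemma 9 gives $G(u,z)\ge\frac12$ when $a(u,z)\cdot\chi=1$, and $G(u,z)\le-\frac12$ otherwise. Therefore
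$$\Big|\mathbb E_{u,z}\,G(u,z)(-1)^{a(u,z)\cdot\chi}\Big|\ge\tfrac12 .$$

The table $G$ is a sum of at most $\rho(W)+1$ tables. One of them, divided by $2W$, thus satisfies (4) with $x=\chi$. That table is nonzero, so it is either $g_\star$ or $g_y$ for a queried string $y$. Hence $\chi$ is printed. ∎

## 5. Proofs of the remaining results

**Proof of Theorem 2.** Each of H2, H3, H4, H5 and H7 implies H8, by Propositions 8, 10 and 12. Theorem 1 shows that H8 implies P = NP.

Conversely, suppose P = NP. Then satisfiability vectors are computable in polynomial time, which gives H2, H3, H5 and H8. Both classes in H4 equal FP. Finally, SAT many-one reduces to the sparse set $\{1\}$, which gives H7. ∎

**Proof of Theorem 3.** Combine Theorem 1 with Proposition 10 for (a), and with Proposition 12 for (b). The bound $2^{O(\log^d n)}$ is preserved under polynomial changes of length, so it extends from SAT to all of NP. Padding then gives EXP = NEXP. ∎

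**Proof of Corollary 4.** (a) Suppose $A$ is not p-superterse. Then, for some $k$, the membership vector of $k$ strings can be computed with $k-1$ queries. Trying all answer sequences gives at most $2^{k-1}$ candidates, so we can exclude a vector. Thus $A$ is $k$-membership comparable. If $A$ is NP-hard under truth-table reductions, then H3 holds, and P = NP.

(b) Define $F$ as follows. If a string of length $\ell$ encodes a batch of $f(\ell)+1$ circuits followed by padding, then $F$ returns their satisfiability vector. Otherwise $F$ returns the empty string. Clearly $f(\ell)+1$ parallel queries to SAT suffice to compute $F$.

Suppose $f(\ell)$ queries to some oracle suffice. Trying all $2^{f(\ell)}=\mathrm{poly}(\ell)$ answer sequences gives at most $2^{f(\ell)}$ candidates. We can therefore exclude one of the $2^{f(\ell)+1}$ vectors in polynomial time.

Choose a constant $c$ such that $k(n)=c\lceil\log(n+2)\rceil>f(n^2)$ for all $n$. Given $k(n)$ circuits of length at most $n$, encode the first $f(n^2)+1$ of them in a string of length $\ell=n^2$. This is possible for all large $n$, and the remaining lengths are handled by a table. Exclude a vector for those circuits and extend it arbitrarily to $k(n)$ bits. This proves H5, so P = NP. ∎

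## 6. Limits of relativizing proofs

Our algorithms only evaluate circuits and combine them into larger circuits. All the results therefore hold relative to any oracle $O$, with SAT replaced by the set $\mathrm{SAT}^O$ of satisfiable circuits with $O$-gates.

Beigel, Buhrman and Fortnow [BBF98] constructed an oracle relative to which $\mathrm P=\oplus\mathrm P$ and NP = EXP. There H6 holds and H1 fails. Together with Theorem 2, this determines all relativizing implications among the six hypotheses: H1–H5 are equivalent, they imply H6, and H6 does not imply them.

The logarithmic arity in H5 is also optimal for relativizing proofs. For arities $\log^d n$ with $d\ge2$, a stronger oracle result appears in [BD26b]. The following simple construction, in the style of [BGS75], covers every arity beyond $O(\log n)$.

**Proposition 13.** If $k(n)/\log n$ is unbounded, there is an oracle $O$ such that $\mathrm P^O\ne\mathrm{NP}^O$ and $\mathrm{SAT}^O$ is $k(n)$-membership comparable relative to $O$.

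*Proof.* Put $\ell_0=1$. For $i\ge1$, let $\ell_i$ be the least integer greater than $2^{\ell_{i-1}}$ for which
$$h_i=\min\{k(\ell_i)-1,\ \ell_i\}\qquad\text{satisfies}\qquad 2^{h_i}>\ell_i^{\,i}+i.$$
Such an integer exists by the assumption on $k$. The values $\ell_i\le n$ can be found in time $\mathrm{poly}(n)$.

The *candidates* at stage $i$ are the strings $z0^{\ell_i-h_i}$ with $|z|=h_i$. The oracle $O$ is the disjoint union of a PSPACE-complete set and a set $Y$. The set $Y$ contains at most one candidate from each stage, and nothing else.

*Diagonalization.* Enumerate the deterministic oracle machines, each infinitely often, and clock the $i$-th at $n^i+i$ steps. At stage $i$, run it on $0^{\ell_i}$ with the oracle built so far. If it rejects, add to $Y$ a stage-$i$ candidate that it did not query. Later stages add only strings too long for this run to query. Hence $\{0^\ell: Y\cap\{0,1\}^\ell\ne\varnothing\}$ lies in $\mathrm{NP}^O\setminus\mathrm P^O$.

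*The comparator.* Given $1^n$ and $k(n)$ circuits of length at most $n$, let $i\ge1$ be the last stage with $\ell_i\le n$. Since $2^{\ell_{i-1}}<n$, all earlier stages of $Y$ can be read by exhaustive search. The circuits cannot query later stages.

The part of $Y$ that matters thus has at most $2^{h_i}+1<2^{k(n)}$ remaining possibilities. If $n<\ell_1$, it has only one. Each possibility determines one satisfiability vector, so some vector arises from none of them. Given what has been read, the first such vector is computable in polynomial space. It can therefore be computed in polynomial time using the PSPACE-complete part of $O$. ∎
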